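\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.4in, centering]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title{The Falconer distance problem below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Falconer's lattice example suggests that a compact set $E\subset\R^d$ of Hausdorff dimension $s<d/2$ should determine a set of distances of dimension at least $2s/d$. We show that this is false for every $d\ge4$ and every $0<s<d/2$. In fact, there is a compact set of dimension $\lfloor d/2\rfloor-1$ whose entire distance set has Hausdorff dimension zero.

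This threshold is sharp: above it, the dimension of the distance set grows at least linearly, at a rate independent of $d$. For even $d\ge 4$ we find the least possible dimension exactly on an interval to the right of the threshold, where it equals $s-\frac d2+1$. All of these results also hold for the box set of Borges, Iosevich and Ou.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge2$ and write $\dim$ for Hausdorff dimension. To a compact set $E\subset\R^d$ we attach its distance set
\[
\Delta(E)=\{|x-y|\colon x,y\in E\}
\]
and its box set
\[
\Box(E)=\Big\{\sqrt{|x-y|^2+|x-z|^2}\colon x,y,z\in E,\ y\ne z\Big\}.
\]
The latter was introduced by Borges, Iosevich and Ou \cite{BIO}. The choice $z=x$ shows that $\dim\Box(E)\ge\dim\Delta(E)$. This paper addresses two questions.

\begin{enumerate}
\item Which Hausdorff dimensions of $E$ force $\Delta(E)$, or $\Box(E)$, to have positive Hausdorff dimension?
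\item Are lattices the worst case? That is, if $\dim E<d/2$, must $\Delta(E)$ and $\Box(E)$ have dimension at least $\frac2d\dim E$?
\end{enumerate}

Both go back to Falconer \cite{Fal85}. He proved that
\begin{equation}\label{eq:falconer}
\dim\Delta(E)\ge\min\Big\{\dim E-\frac{d-1}2,\,1\Big\},
\end{equation}
and he used neighborhoods of lattices to build sets of dimension $s$ with $\dim\Delta(E)\le 2s/d$. The exponent $2/d$ is that of the Erd\H os distinct distances problem. The same example is the source of the critical dimension $d/2$, both in Falconer's conjecture and in the conjecture made for $\Box(E)$ in \cite{BIO}. After a long series of partial results, among them \cite{GIOW,DORZ}, Falconer's conjecture was recently proved by OpenAI \cite{OAI} (see also \cite{BIY}): if $\dim E>d/2$, then $\Delta(E)$ has positive Lebesgue measure. So lattices do locate the critical dimension correctly.

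Much less is understood below $d/2$. Shmerkin and Wang \cite{SW} proved the lattice bound for planar sets of equal Hausdorff and packing dimension. Bounds for general sets are given in \cite{SW,DORZ,FS}; see also \cite{CS} for recent work in higher dimensions. When $d\ge3$ and $\dim E\le(d-1)/2$, none of the estimates in \cite{Fal85,SW,DORZ} gives a positive lower bound for $\dim\Delta(E)$. Moreover, for $d\ge4$ the bounds of \cite{SW} for general sets control only the Minkowski dimension, because $E$ may concentrate near hyperplanes. We will see that concentration near affine subspaces is a real obstruction, and a severe one.

\subsection*{Main results and methods}

Throughout the paper
\[
m=\lfloor d/2\rfloor .
\]
Our first theorem answers question (1) completely.

\begin{thm}\label{thm:threshold}
If $d\ge4$, there is a compact set $E\subset\R^d$ with
\[
\dim E=m-1\qquad\text{and}\qquad \dim\Delta(E)=\dim\Box(E)=0 .
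\]
Conversely, if $d\ge2$ and $E\subset\R^d$ is compact with $\dim E>m-1$, then
\begin{equation}\label{eq:lower}
\dim\Box(E)\ge\dim\Delta(E)\ge\tfrac19\min\{\dim E-m+1,\,1\}.
\end{equation}
\end{thm}

The first assertion is one member of a family of examples. For $0<s<d/2$ put
\[
\theta_d(s)=\begin{cases}\max\{s-m+1,\,0\},& d\text{ even},\\[2pt]
\frac23\max\{s-m+1,\,0\},& d\text{ odd}.\end{cases}
\]

\begin{thm}\label{thm:examples}
Let $d\ge2$ and $0<s<d/2$. There is a compact set $E\subset\R^d$ with $\dim E=s$ such that $\dim\Delta(E)\le\dim\Box(E)\le\theta_d(s)$.
\end{thm}

For $d=2,3$ one has $\theta_d(s)=2s/d$. For $d\ge4$ one has $\theta_d(s)<2s/d$ whenever $0<s<d/2$, so the answer to question (2) is negative in the whole range. In even dimensions, Theorem \ref{thm:examples} also shows that \eqref{eq:falconer} is always within $1/2$ of the truth. Near the threshold these examples are extremal.

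\begin{thm}\label{thm:exact}
There is an absolute constant $c>0$ with the following property. If $d\ge4$ is even and $\frac d2-1\le s\le\frac d2-1+cd^{-2}$, then
\[
\min\dim\Delta(E)=\min\dim\Box(E)=s-\frac d2+1,
\]
where the minima run over compact sets $E\subset\R^d$ of dimension $s$.
\end{thm}

Together with \cite{OAI}, these theorems say that the least possible dimension of $\Delta(E)$ does not rise gradually from $0$ to $1$ as $\dim E$ goes from $0$ to $d/2$. The whole transition occurs between $m-1$ and $d/2$, in a window of length $1$ or $3/2$.

We use three methods. The first produces the examples. It starts from Lenz's observation (see \cite{Erd}) that two concentric circles in orthogonal planes of $\R^4$ are at constant distance from each other. This configuration was brought into the fractal unit distance problem by D.~Oberlin and R.~Oberlin \cite{OO}. By itself it says nothing about $\Delta(E)$, since it controls only one pair of pieces of $E$, and each circle already determines an interval of distances. We need \emph{every} pair of distinct points of $E$ to lie very near a Lenz configuration at infinitely many scales.

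It is natural to treat pairs of pieces one at a time, as in the pattern avoidance constructions of Keleti \cite{Kel}, M\'ath\'e \cite{Mathe} and Fraser and Pramanik \cite{FP}. However, each treatment splits both pieces and so creates new pairs. We show in Section \ref{sec:thinning} that the process terminates if the restrictions are nested in the right order. In odd dimensions the one remaining coordinate carries a grid of the type used in \cite{IS}, and this is the source of the factor $2/3$.

The second method, in Section \ref{sec:slicing}, proves \eqref{eq:lower}. Generic slicing reduces the problem to a bilinear form in at most five variables. A K\H ov\'ari--S\'os--Tur\'an count then applies, with a constant that does not depend on $d$.

The third method, in Section \ref{sec:rigidity}, proves Theorem \ref{thm:exact}. We show that a very popular distance forces an approximate Lenz structure, as it does for finite sets \cite{Swa}. We then estimate the contribution of this structure sharply by an $L^2$ argument in the spirit of Kaufman \cite{Kau}.

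\subsection*{Further extensions}

The set in Theorem \ref{thm:examples} works simultaneously for all the multilinear box sets $\Box_n(E)$ of \cite{BIO}; see Theorem \ref{thm:sums}.

The phenomenon is specific to Hausdorff dimension. The squared distances to at most $d+1$ suitable points of $E$ embed $E$ bi-Lipschitzly in a Euclidean space. Hence the lower Minkowski dimension of $\Delta(E)$ is always at least $\dim E/(d+1)$.

We do not determine the least possible dimension throughout the transition window. We expect it to be $\theta_d(s)$. This remains open for odd $d$, for $d=2$, and for even $d\ge 4$ beyond the range of Theorem \ref{thm:exact}.

\section{The thinning method}\label{sec:thinning}

This section contains the construction. We prove the following statement.

\begin{thm}\label{thm:sums}
Let $d\ge2$ and $0<s<d/2$. There is a compact set $E\subset\R^d$ with $\dim E=s$ such that, for every $n\ge1$,
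\[
\dim\Big\{\sum_{i=1}^n|x-y_i|^2\colon x,y_1,\dots,y_n\in E\Big\}\le\theta_d(s).
\]
\end{thm}

The square root is locally bi-Lipschitz on $(0,\infty)$. So Theorem \ref{thm:examples} follows, and the case $s=m-1$ gives the first half of Theorem \ref{thm:threshold}.

In this section a \emph{measure} is a finite positive Borel measure with compact support and finite $s$-energy
\[
I_s(\mu)=\iint|x-y|^{-s}\,d\mu(x)\,d\mu(y)=c_{d,s}\int|\hat\mu(\xi)|^2|\xi|^{s-d}\,d\xi
\]
(see \cite[Chapter 12]{Mat}). We write $\|\mu\|$ for the square root of the last expression. This is a Hilbert space norm on differences of measures. We call $\nu$ an \emph{$\eps$-perturbation} of $\mu$ if $\|\nu-\mu\|<\eps$ and $\spt\nu$ lies in the $\eps$-neighborhood of $\spt\mu$. A perturbation of a perturbation is again one, and the sizes add.

\subsection{Thinning a measure inside a plane}

\begin{lem}\label{lem:thin}
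Let $P\subset\R^d$ be an affine $k$-plane, and let $\Phi\colon P\to\R^j$ be a polynomial map whose differential has rank $j$ at some point. Let $\Gamma$ be a dense subgroup of $\R^j$, and let $K\subset\Gamma$ be a nonempty compact set with
\[
s<k-j+\dim K .
\]
Then, for each $\eps>0$, every measure $\mu$ on $P$ has an $\eps$-perturbation $\nu$ supported on $P$ such that $\Phi(\spt\nu)$ is contained in finitely many translates of $K$ by elements of $\Gamma$. In particular, $\Phi(\spt\nu)\subset\Gamma$.
\end{lem}

\begin{proof}
Note that $s<k$. Convolving $\mu$ with an approximate identity in the directions of $P$ gives arbitrarily small perturbations, by dominated convergence on the Fourier side. We may therefore assume that $\mu$ has a bounded density on $P$.

The set where $\Phi$ has rank less than $j$ is closed and null. By dominated convergence in the energy integral, we may assume that $\spt\mu$ avoids it. Splitting $\mu$ into finitely many pieces, we may further assume that $\spt\mu$ lies in a relatively open set $U\subset P$ on which $\Phi$ forms the last $j$ components of a bi-Lipschitz chart $\Psi\colon U\to\R^{k-j}\times\R^j$ with open image. Put $\mu'=\Psi_*\mu$.

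By Frostman's lemma, $[0,1]^{k-j}\times K$ carries a nonzero measure $\lambda$ of finite $s$-energy. Fix $p\in\spt\lambda$, and let $\lambda_n$ be the restriction of $\lambda$ to $B(p,1/n)$, normalized to have mass one. Let $T_v$ denote translation by $v$. The measure
\[
\mu'*T_{-p}\lambda_n=\int T_{v-p}\lambda_n\,d\mu'(v)
\]
has energy at most $I_s(\mu')$, because $|\hat\lambda_n|\le1$.

For fixed $n$, the map $v\mapsto T_v\lambda_n$ is uniformly continuous in the energy norm of $\R^k$. We can thus approximate the last integral, to within $1$ in norm, by a Riemann sum
\[
\nu_n'=\sum_i\mu'(D_i)\,T_{v_i}\lambda_n .
\]
Here $\{D_i\}$ is a sufficiently fine finite partition of $\spt\mu'$, and $v_i+p$ is within $1/n$ of every point of $D_i$. Since $\Gamma$ is dense, we can take $v_i\in\R^{k-j}\times\Gamma$. The measures $\nu'_n$ have bounded energy, converge weakly to $\mu'$, and are supported in the $2/n$-neighborhood of $\spt\mu'$.

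For large $n$ let $\nu_n=(\Psi^{-1})_*\nu_n'$. These measures satisfy the required condition on $\Phi(\spt\nu_n)$, and their supports lie in the $\eps$-neighborhood of $\spt\mu$. They have bounded energy because $\Psi$ is bi-Lipschitz, and $\hat\nu_n\to\hat\mu$ pointwise. Hence $\hat\nu_n\to\hat\mu$ weakly in $L^2(|\xi|^{s-d}d\xi)$. By Mazur's theorem, some finite convex combination $\nu$ of the $\nu_n$ satisfies $\|\nu-\mu\|<\eps$.
\end{proof}

The groups to which we apply the lemma come from Falconer's example.

\begin{lem}\label{lem:groups}
For $0<\gamma<1$ there are dense subgroups $A,G\subset\R$ with $A\cdot A\subset G$ and $\dim G\le\gamma$, and compact sets $A_0\subset A$, $G_0\subset G$ with $\dim A_0=\gamma/2$ and $\dim G_0=\gamma$.
\end{lem}

\begin{proof}
Take a rapidly increasing sequence of integers $q_i$ with $q_i\mid q_{i+1}$, and put $\delta_i=q_i^{-2/\gamma}$. Define
\[
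A=\{x\colon \sup_i\delta_i^{-1}\dist(x,q_i^{-1}\Z)<\infty\},\qquad
G=\{x\colon \sup_i\delta_i^{-1}\dist(x,q_i^{-2}\Z)<\infty\}.
\]
These are groups containing every $q_i^{-1}\Z$, and $A\cdot A\subset G$. The group $G$ is a countable union of sets, each covered for every $i$ by $O(\delta_i^{-\gamma})$ intervals of length $O(\delta_i)$. Thus $\dim G\le\gamma$. Let $A_0$ and $G_0$ consist of the points of $[0,1]$ for which the respective supremum is at most $1$. Their dimensions are computed in \cite[Example 4.7]{Fal03}.
\end{proof}

\subsection{Three nested restrictions}

For compact sets $X,Y_1,\dots,Y_n$ let
\[
\Sigma(X;Y_1,\dots,Y_n)=\Big\{\sum_{i=1}^n|x-y_i|^2\colon x\in X,\ y_i\in Y_i\Big\},
\]
and write $\Sigma_n(X,Y)$ when all the $Y_i$ equal $Y$. Let $\HH^h_\infty$ denote Hausdorff content. We use the following fact repeatedly.

\medskip
\noindent\textbf{Stability.} \emph{A strict inequality $\HH^h_\infty(\Sigma(X;Y_1,\dots,Y_n))<\eps$ remains true when the sets are replaced by sufficiently small neighborhoods.}
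\medskip

Indeed, the content can be computed with open covers, and the sets are compact. So once such an inequality has been achieved for the supports of certain measures, it survives any finite sequence of later perturbations, provided that each is chosen small enough.

\begin{prop}\label{prop:pair}
Let $\theta_d(s)<h<1$, $n\ge1$ and $\eps>0$. Any two measures $\alpha,\beta$ on $\R^d$ have $\eps$-perturbations $\alpha',\beta'$ with
\[
\HH^h_\infty\big(\Sigma_n(\spt\alpha',\spt\beta')\big)<\eps .
\]
\end{prop}

\begin{proof}
Let $e=d-2m\in\{0,1\}$, and write points of $\R^d$ as $x=(x',x'',x_0)\in\R^m\times\R^m\times\R^e$. When $e=0$, all terms involving $x_0$ and $y_0$ are to be omitted. Choose $\gamma$ with $\theta_d(s)<\gamma<h$, and take the sets of Lemma \ref{lem:groups}. Then $\HH^h_\infty(G)=0$ and
\begin{equation}\label{eq:room}
s<m-1+\gamma+\frac{e\gamma}2\le m-1+\dim(A_0^e\times G_0).
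\end{equation}
We make finitely many perturbations, of total size less than $\eps$, and keep the names $\alpha,\beta$ throughout.

\smallskip
\emph{Step 1: put $\alpha$ on planes.} Apply Lemma \ref{lem:thin} to $\alpha$ with $P=\R^d$, $\Phi(x)=x''$, $\Gamma=\Q^m$ and $K=\{0\}$. This is allowed because $s<m+e$. Now $\alpha=\sum_{a\in\mathcal A}\alpha_a$, where $\mathcal A$ is finite and $\alpha_a$ is supported on the $(m+e)$-plane $P_a=\{x''=a\}$.

We treat the elements $a\in\mathcal A$ one after another. By stability and the subadditivity of content, it suffices to show, for a single $a$, that arbitrarily small perturbations of $\alpha_a$ and of the current $\beta$ achieve
\begin{equation}\label{eq:onea}
\HH^h_\infty\big(\Sigma_n(\spt\alpha_a,\spt\beta)\big)<\eps/\#\mathcal A .
\end{equation}
The other pieces of $\alpha$ are not touched while this is done.

\smallskip
\emph{Step 2: put $\beta$ on spheres around $P_a$.} Apply Lemma \ref{lem:thin} to $\beta$ with $P=\R^d$ and
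\[
\Phi(y)=\big(y',\,y_0,\,|y''-a|^2+y_0^2\big),\quad \Gamma=\Q^m\times A^e\times G,\quad K=\{0\}\times A_0^e\times G_0 .
\]
Here $k-j=m-1$, so the hypothesis follows from \eqref{eq:room}. Afterwards there is a finite set $\mathcal B\subset\R^m$ such that every $y\in\spt\beta$ satisfies
\begin{equation}\label{eq:y}
y'\in\mathcal B,\qquad y_0\in A,\qquad |y''-a|^2+y_0^2\in G .
\end{equation}
Put $Y_b=\spt\beta\cap\{y'=b\}$. The measure $\beta$ stays fixed during the next step.

\smallskip
\emph{Step 3: thin $\alpha_a$ inside $P_a$.} We run through the finitely many tuples $(b_1,\dots,b_n)\in\mathcal B^n$. For each of them, apply Lemma \ref{lem:thin} to the current $\alpha_a$ with $P=P_a$ and
\[
\Phi(x)=\Big(x_0,\ \sum_{i=1}^n|x'-b_i|^2+nx_0^2\Big),\quad\Gamma=A^e\times G,\quad K=A_0^e\times G_0 .
\]
Again $k-j=m-1$. Just after this application, for $x\in\spt\alpha_a$ and $y_i\in Y_{b_i}$ we have
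\[
\sum_{i=1}^n|x-y_i|^2=\Big(\sum_{i=1}^n|x'-b_i|^2+nx_0^2\Big)+\sum_{i=1}^n\big(|y_i''-a|^2+y_{i,0}^2\big)-2\sum_{i=1}^nx_0\,y_{i,0} .
\]
By \eqref{eq:y} and $A\cdot A\subset G$, this number belongs to $G$. Thus $\Sigma(\spt\alpha_a;Y_{b_1},\dots,Y_{b_n})$ has content zero.

The new $\alpha_a$ is still supported on $P_a$, so we can go on to the next tuple. By stability, we can do so while keeping the content for each earlier tuple below $\eps/(\#\mathcal A\cdot\#\mathcal B^n)$. After the last tuple, \eqref{eq:onea} holds.
\end{proof}

\begin{rem}
The order of the steps is what makes the process finite. Step 3 breaks $\alpha_a$ into many small pieces, but all of them remain in $P_a$. The spheres chosen in Step 2 are therefore still in Lenz position with respect to each piece, and need not be chosen again.
\end{rem}

\subsection{Proof of Theorem \ref{thm:sums}}

Choose numbers $h_l<1$ that decrease strictly to $\theta_d(s)$. Let $\mu_0$ be a measure with $\|\mu_0\|=1$, and let $U_0$ be a compact neighborhood of its support. We construct measures $\mu_l$, and compact neighborhoods $U_l\subset U_{l-1}$ of their supports, such that $\|\mu_l-\mu_{l-1}\|\le2^{-l-1}$ and
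\begin{equation}\label{eq:stage}
\HH^{h_l}_\infty\Big(\Big\{\sum_{i=1}^n|x-y_i|^2\colon x,y_i\in U_l,\ |x-y_i|\ge1/l\text{ for all }i\Big\}\Big)<2^{-l}\quad\text{for }n\le l .
\end{equation}

Suppose that $\mu_{l-1}$ and $U_{l-1}$ are given. Mollify $\mu_{l-1}$, and restrict the result to a union of slightly shrunken cubes from a fine grid. This gives an arbitrarily small perturbation whose support lies in finitely many disjoint open sets $O_1,\dots,O_M\subset U_{l-1}$, each of diameter less than $1/l$.

For each $p\le M$ and $n\le l$ in turn, apply Proposition \ref{prop:pair} with $h=h_l$. Take for $\alpha$ the part of the current measure in $O_p$, and for $\beta$ the rest. We choose the perturbations so small that $\alpha$ stays in $O_p$, $\beta$ stays in $\bigcup_{q\ne p}O_q$, and the earlier bounds persist. The resulting measure $\mu_l$ is within $2^{-l-1}$ of $\mu_{l-1}$ and satisfies
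\[
\HH^{h_l}_\infty\big(\Sigma_n(\spt\mu_l\cap O_p,\ \spt\mu_l\setminus O_p)\big)<2^{-l}/M\qquad(p\le M,\ n\le l).
\]
If $x\in O_p$ and $|x-y|\ge1/l$, then $y\notin O_p$. So stability gives \eqref{eq:stage} for a small enough neighborhood $U_l$ of $\spt\mu_l$.

Let $E'=\bigcap_lU_l$. The $\hat\mu_l$ converge in $L^2(|\xi|^{s-d}d\xi)$, and the limit is nonzero because $\|\mu_l-\mu_0\|\le1/2$. The masses of the $\mu_l$ are bounded, since their energies and supports are. A weak subsequential limit is therefore a nonzero measure on $E'$ with finite $s$-energy. Consequently $\HH^s(E')>0$, and $E'$ has a compact subset $E$ of dimension exactly $s$ (see \cite[Chapter 8]{Mat}).

Fix $l_0\ge n$, and consider the sums $\sum_{i\le n}|x-y_i|^2$ with $x,y_i\in E$ and all $|x-y_i|\ge1/l_0$. They form a set to which \eqref{eq:stage} applies for every $l\ge l_0$, so its dimension is at most $\theta_d(s)$. After deleting the terms with $y_i=x$, every nonzero sum in Theorem \ref{thm:sums} lies in one of these countably many sets. \qed

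\section{The slicing approach}\label{sec:slicing}

Here we prove \eqref{eq:lower}, which completes the proof of Theorem \ref{thm:threshold}. We may assume that $E$ lies in the unit ball. Fix
\[
0<\kappa<\min\{\dim E-m+1,\,1\}.
\]
It suffices to show that $\dim\Delta(E)\ge\kappa/9$.

Write $\pi_C$ for the orthogonal projection onto a subspace $C$. For a triple $\mathbf x=(x_1,x_2,x_3)$ in the unit ball, define
\[
\tau_C(\mathbf x)=\min\Big\{\Big|\sum_{i=1}^3\lambda_i\big(\pi_Cx_i,\ |x_i-b|^2,\ 1\big)\Big|\colon \lambda\in\R^3,\ |\lambda|=1,\ b\in\R^d,\ |b|\le1\Big\}.
\]
This is a continuous function of $(C,\mathbf x)$. It measures the linear independence of the three lifted points.

\begin{lem}\label{lem:triple}
Let $F$ be a subspace, and let $C$ be a uniformly random subspace of $F$ of a fixed dimension at least $2$. If $x_1,x_2,x_3$ are distinct points of the unit ball lying in a translate of $F$, then
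\[
\mathbb E_C\,\tau_C(\mathbf x)^{-\kappa}\lesssim\sum_{\{i,j,k\}=\{1,2,3\}}|x_i-x_j|^{-\kappa}|x_i-x_k|^{-\kappa}.
\]
\end{lem}

\begin{proof}
Let $L\subset F$ be a two-dimensional subspace containing the differences $x_i-x_j$. Put $\omega=\min\{|\pi_Cz|\colon z\in L,\ |z|=1\}$, and assume that $\omega>0$, which holds almost surely. Take $\lambda,b$ attaining $\tau=\tau_C(\mathbf x)$. Then $|\sum\lambda_i|\le\tau$. Since $\sum\lambda_i(x_i-x_1)\in L$, we obtain successively
\[
\Big|\sum\lambda_ix_i\Big|\lesssim\tau/\omega,\qquad\Big|\sum\lambda_i|x_i|^2\Big|\lesssim\tau/\omega .
\]
Thus $|\sum\lambda_if(x_i)|\lesssim\tau/\omega$ for every linear combination $f$ of $1$, $|x|^2$ and the coordinates that has bounded coefficients.

After relabeling, $|\lambda_1|\gtrsim1$. Take $f(x)=(x-x_2)\cdot(x-x_3)$, and then take for $f$ the components of the affine map $(x-x_2)\wedge(x-x_3)$. All of these functions vanish at $x_2$ and $x_3$. Since $|u||v|\le|u\cdot v|+|u\wedge v|$, we conclude that
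\[
|x_1-x_2|\,|x_1-x_3|\lesssim\tau/\omega .
\]

It remains to check that $\mathbb E\,\omega^{-\kappa}<\infty$. By rotation invariance, we may fix $C$ and let $L$ be the column span of a standard Gaussian $(\dim F)\times2$ matrix $M$. Then $\omega\ge|\det M_0|/\|M\|_{\rm op}^2$, where $M_0$ consists of two rows of $M$ corresponding to orthonormal vectors in $C$. The variable $|\det M_0|^{-1}$ has finite moments of every order less than $1$, and $\|M\|_{\rm op}$ has finite moments of all orders. H\"older's inequality finishes the proof.
\end{proof}

Consider pairs of subspaces $C\subset F$, where $F$ has codimension $m-1$ and
\[
\dim C=d-2(m-1)\in\{2,3\}.
\]
Call such a pair \emph{good} if there is a probability measure $\alpha$, supported on the intersection of $E$ with a translate of $F$, such that $\int\tau_C^{-\kappa}\,d\alpha^3<\infty$. By weak compactness and lower semicontinuity, the pairs for which this integral can be made at most $M$ form a compact set. So the good pairs form a Borel set.

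Since $\dim E>m-1+\kappa$, the Marstrand--Mattila slicing theorem \cite[Chapter 10]{Mat} says that, for almost every $F$, some translate of $F$ meets $E$ in a set of dimension greater than $\kappa$. (For $m=1$ there is nothing to slice.) Let $\alpha$ be a Frostman measure on this slice with exponent greater than $\kappa$. The right side of Lemma \ref{lem:triple} is then $\alpha^3$-integrable, so $(F,C)$ is good for almost every $C\subset F$. Hence almost every pair is good.

By applying a random rotation to a fixed decomposition, we find an orthogonal decomposition
\[
\R^d=N\oplus C\oplus N',\qquad\dim N=\dim N'=m-1,
\]
for which both $(N\oplus C,C)$ and $(C\oplus N',C)$ are good. Let $\alpha$ and $\beta$ be the corresponding measures. They are supported on $a+(N\oplus C)$ and $b+(C\oplus N')$ respectively, where $a\in N'$, $b\in N$ and $|a|,|b|\le1$. For $x\in\spt\alpha$, $y\in\spt\beta$ and $0\le t\le4$ we have
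\[
|x-y|^2-t=\tilde x\cdot\tilde y,
\]
where
\[
\tilde x=\big(\pi_Cx,\ |x-b|^2,\ 1\big),\qquad\tilde y=\big(-2\pi_Cy,\ 1,\ |y-a|^2-|a|^2-|b|^2-t\big).
\]
These vectors lie in the space $C\times\R^2$, which has dimension at most $5$.

Let $p=(\alpha\times\beta)\{(x,y)\colon||x-y|^2-t|\le\delta\}$. Two applications of H\"older's inequality, as in \cite{KST}, show that the pairs of triples $(\mathbf x,\mathbf y)$ with
\begin{equation}\label{eq:K33}
|\tilde x_i\cdot\tilde y_j|\le\delta\qquad(1\le i,j\le3)
\end{equation}
have $\alpha^3\times\beta^3$-measure at least $p^9$.

Suppose that \eqref{eq:K33} holds and that $\tau_C(\mathbf x)\tau_C(\mathbf y)>0$. The $\tilde x_i$ and the $\tilde y_j$ then span two three-dimensional subspaces, which must share a unit vector
\[
v=\sum\lambda_i\tilde x_i=\sum\lambda_j'\tilde y_j .
\]
Here $|\lambda|\le\tau_C(\mathbf x)^{-1}$ and $|\lambda'|\lesssim\tau_C(\mathbf y)^{-1}$. Expanding $v\cdot v=1$ gives $\tau_C(\mathbf x)\tau_C(\mathbf y)\lesssim\delta$. By Markov's inequality,
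\[
p^9\lesssim\delta^\kappa\int\tau_C^{-\kappa}\,d\alpha^3\int\tau_C^{-\kappa}\,d\beta^3\lesssim\delta^\kappa ,
\]
uniformly in $t$ and $\delta$. The image of $\alpha\times\beta$ under $(x,y)\mapsto|x-y|^2$ therefore satisfies a Frostman condition with exponent $\kappa/9$. It follows that $\dim\Delta(E)\ge\kappa/9$. \qed

\section{The rigidity method in even dimensions}\label{sec:rigidity}

In this section $d=2m\ge4$. The lower bound in Theorem \ref{thm:exact} comes from the following estimate for a single distance.

\begin{thm}\label{thm:single}
There is an absolute constant $c>0$ with the following property. Let $0<\eta\le cd^{-2}$ and $s=m-1+\eta$. Let $\mu$ be a probability measure on the unit ball with $\mu(B(x,r))\le C_\mu r^s$ for all $x$ and $r$. Then, for $0<t_0\le t\le2$ and $0<\delta<1$,
\[
(\mu\times\mu)\{(x,y)\colon||x-y|^2-t^2|\le\delta\}\lesssim\delta^\eta ,
\]
with a constant depending only on $d,\eta,t_0$ and $C_\mu$.
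\end{thm}

We first explain why Theorem \ref{thm:exact} follows. Suppose that $m-1+\eta<\dim E$ with $0<\eta\le cd^{-2}$, and let $\mu$ be a Frostman measure on $E$ with exponent $m-1+\eta$. For small $t_0$, the pairs with $|x-y|\ge t_0$ have positive $\mu\times\mu$-measure. The theorem and the mass distribution principle give $\dim\Delta(E)\ge\eta$. Letting $\eta$ increase to $\dim E-m+1$ gives the lower bound, and Theorem \ref{thm:examples} shows that it is attained.

We turn to the proof of Theorem \ref{thm:single}, and assume that $\delta$ is small. Move the mass of each cube of a $\delta$-grid to its center. Then $\mu$ is finitely supported and satisfies the ball condition for $r\ge\delta$. It suffices to bound $|\mathcal G|:=(\mu\times\mu)(\mathcal G)$, where $\mathcal G$ is the symmetric set of pairs of atoms with $||x-y|^2-t^2|\le C\delta$. We refer to these pairs as edges. For $H\subset\mathcal G$ let $H(x)=\{y\colon(x,y)\in H\}$.

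Put
\[
w=\delta^\eta,\qquad\rho=\delta^{1/2},\qquad\tau=\delta^{3/4}.
\]
We write $A\lessapprox B$ if $A\lesssim\delta^{-C'd^2\eta}B$ for an absolute constant $C'$. This notation is used a bounded number of times, and we choose $c$ so small that each such loss is at most $\delta^{-1/100}$.

\subsection{Frames}

\begin{lem}\label{lem:flat}
If $F$ is an affine plane of dimension $k\le m-1$ and $\delta\le r\le1$, then for every atom $x$,
\[
\mu\{y\in\mathcal G(x)\colon\dist(y,F)\le r\}\lesssim r^{1/2}.
\]
\end{lem}

\begin{proof}
For $k=0$ this follows from the ball condition. Otherwise, let $\pi$ be the nearest point projection onto $F$. Every $y$ in the set satisfies $|\pi y-\pi x|^2=t^2-\dist(x,F)^2+O(r)$. The set therefore lies within $O(r^{1/2})$ of a point or of a $(k-1)$-sphere of bounded radius. It is covered by $O(r^{-(k-1)/2})$ balls of radius $r^{1/2}$, and $s-k+1\ge1$.
\end{proof}

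Call $\mathbf y=(y_0,\dots,y_m)$ a \emph{$\gamma$-frame} if each $y_j$, $j\ge1$, is at distance at least $\gamma$ from the affine span of its predecessors. Its affine span $F(\mathbf y)$ is an $m$-plane. The matrix with columns $y_j-y_0$ has least singular value $\gtrsim\gamma^m$, since its singular values are bounded and have product at least $\gamma^m$.

Choosing points one at a time and using Lemma \ref{lem:flat}, we obtain the following, for a small constant $c_1>0$:
\begin{equation}\label{eq:frames}
\begin{gathered}
\text{if $Y\subset\mathcal G(x)$ and $\mu(Y)\ge u\ge\delta^{1/4}$, then the $c_1u^2$-frames}\\
\text{in $Y^{m+1}$ have $\mu^{m+1}$-measure at least $(u/2)^{m+1}$.}
\end{gathered}
\end{equation}
When no parameter is specified, a frame means a $c_1w^2$-frame.

\subsection{The Lenz structure}

The next proposition says that, apart from a negligible set of edges, the neighbors of each point lie near a single $(m-1)$-sphere, and adjacent points have nearly concentric spheres.

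\begin{prop}\label{prop:structure}
There is a symmetric set $\mathcal G_2\subset\mathcal G$ with $|\mathcal G\setminus\mathcal G_2|\lesssim w$ and the following property. To each vertex $x$ of $\mathcal G_2$ one can attach an $m$-plane $F_x$ and an $(m-1)$-sphere $S_x\subset F_x$, whose center $c_x$ is the point of $F_x$ nearest to $x$. Let $r_x$ be the radius of $S_x$, and let $a_x=|x-c_x|$. Then:
\begin{enumerate}
\item[(i)] $r_x\gtrapprox1$ and $r_x^2+a_x^2=t^2+O(\delta)$;
\item[(ii)] $\mathcal G_2(x)$ lies within $\rho$ of $S_x$;
\item[(iii)] $a_x=r_y+O(\rho)$ for every $(x,y)\in\mathcal G_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Call $x$ popular if $\mu(\mathcal G(x))\ge w$. The edges with an unpopular endpoint have measure at most $2w$. For popular $x$, choose a frame $\mathbf y$ in $\mathcal G(x)$ which minimizes
\[
\mu\{y\in\mathcal G(x)\colon\dist(y,F(\mathbf y))>\tau\}.
\]
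Put $F_x=F(\mathbf y)$, and let $\ell(x)$ be the minimum.

By \eqref{eq:frames}, $(w/2)^{m+1}\int_{\rm popular}\ell\,d\mu$ is at most the measure of the set of $(x,\mathbf y,y)$ such that $\mathbf y$ is a frame, $\dist(y,F(\mathbf y))>\tau$, and $y_0,\dots,y_m,y\in\mathcal G(x)$. Fix $(\mathbf y,y)$. Subtracting the distance equations shows that $x$ satisfies $m+1$ affine equations up to $O(\delta)$. Their matrix has least singular value $\gtrapprox\tau$. So $x$ lies within distance $\lessapprox\delta/\tau$ of a fixed plane of dimension $d-m-1=m-1$. Since also $x\in\mathcal G(y)$, Lemma \ref{lem:flat} gives
\[
\int_{\rm popular}\ell\,d\mu\lessapprox(\delta/\tau)^{1/2}=\delta^{1/8}.
\]
Let $\mathcal G_1$ consist of the edges $(x,y)$ with popular endpoints such that $\dist(y,F_x)\le\tau$ and $\dist(x,F_y)\le\tau$. We have shown that $|\mathcal G\setminus\mathcal G_1|\lesssim w$.

Let $S_x$ be the sphere in $F_x$ with center $c_x$ that passes through the first point of the chosen frame. Each point of that frame has squared distance $t^2-a_x^2+O(\delta)$ from $c_x$, and these points are $c_1w^2$-separated. This proves (i). Each $y\in\mathcal G_1(x)$ satisfies $|y-c_x|^2=r_x^2+O(\tau)$, so $\dist(y,S_x)\lesssim\tau/r_x$. This proves (ii), even for $\mathcal G_1$.

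Now put $\mathcal G_2=\{(x,y)\in\mathcal G_1\colon|c_x-c_y|\le\rho\}$. On $\mathcal G_2$ we have
\[
a_x=|x-c_y|+O(\rho)=r_y+O(\rho),
\]
which is (iii). It remains to show that $H=\mathcal G_1\setminus\mathcal G_2$ has measure at most $2w$.

Suppose not. Then the points $x$ with $\mu(H(x))\ge w$ have measure at least $w$. By \eqref{eq:frames} and Fubini's theorem, there is a frame $\mathbf y$ whose common $H$-neighbors have measure at least $w(w/2)^{m+1}$. These neighbors lie in $\mathcal G(y_0)$. By \eqref{eq:frames} again, they contain a $\gamma$-frame $\mathbf x$ with $\gamma\gtrsim w^{2m+4}$. Note that $\gamma^m\gtrapprox1$.

Let $V$ and $V'$ be the direction spaces of $F(\mathbf y)$ and $F(\mathbf x)$. All the $y_j$ are within $\tau$ of $F_{x_0}$, and they form a frame. Hence $\pi_V$ differs in norm by $\lessapprox\tau$ from the projection onto the direction space of $F_{x_0}$. The same holds with the two sides interchanged. Therefore
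\[
|c_{x_0}-y_0-\pi_V(x_0-y_0)|\lessapprox\tau,\qquad|c_{y_0}-x_0-\pi_{V'}(y_0-x_0)|\lessapprox\tau .
\]
Every pair $(x_i,y_j)$ is an edge, so $(x_i-x_0)\cdot(y_j-y_0)=O(\delta)$. It follows that $\|\pi_V\pi_{V'}\|_{\rm op}\lessapprox\delta$. Since $\dim V+\dim V'=d$, we get $\|\pi_V+\pi_{V'}-I\|_{\rm op}\lessapprox\delta$. Subtracting the two displayed approximations gives $|c_{x_0}-c_{y_0}|\lessapprox\tau$. Thus $|c_{x_0}-c_{y_0}|\le\rho$, contrary to $(x_0,y_0)\in H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:single}}

From here on we allow no loss of a power of $\delta$. For dyadic $r\lesssim1$, let $H_r$ be the set of $(x,y)\in\mathcal G_2$ with $r_x\le r_y$ and $r/2<r_x\le r$. By symmetry, $|\mathcal G_2|\le2\sum_r|H_r|$. By (i) and (iii), every $(x,y)\in H_r$ satisfies
\begin{equation}\label{eq:radii}
r_x\sim a_y\sim r,\qquad r_y\sim a_x\sim1 .
\end{equation}

Partition $\R^d$ into cubes of side $\rho$. For an ordered pair $(Q,Q')$ of cubes, let $v$ be the difference of their centers. Cut both cubes into slabs on which $v\cdot x$ ranges over an interval of length $\delta$. For $x\in Q$ and $y\in Q'$ we have
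\[
|x-y|^2=2v\cdot x-2v\cdot y-|v|^2+O(\rho^2),
\]
and $\rho^2=\delta$. So each slab of either cube is joined by edges to only $O(1)$ slabs of the other.

Let $X_{Q,Q',j}$ be the set of points in the $j$th slab of $Q$ that have an $H_r$-edge into $Q'$. Define $Y_{Q,Q',j}\subset Q'$ in the same way. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|H_r|\lesssim\Big(\sum_{Q,Q',j}\mu(X_{Q,Q',j})^2\Big)^{1/2}\Big(\sum_{Q,Q',j}\mu(Y_{Q,Q',j})^2\Big)^{1/2}.
\end{equation}

For a vertex $x$ of $\mathcal G_2$, lying in the cube $Q$, define
\[
W(x)=\sum_{Q'\colon Q'\cap\mathcal G_2(x)\ne\emptyset}\mu\big(\text{the slab of $Q$ for $(Q,Q')$ that contains $x$}\big).
\]
The first sum in \eqref{eq:CS} is at most the maximum of $W$ over the first endpoints of edges of $H_r$. We claim that
\begin{equation}\label{eq:W}
W(x)\lesssim r_x^{m-1}\,(\delta/b_x)^\eta,\qquad\text{where }b_x=\min\{r_x,a_x\}.
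\end{equation}
The proof applies equally to the slabs of $Q'$ and the second sum.

By (ii), and since $r_x\ge\rho$, each cube $Q'$ occurring in $W(x)$ is within $O(\rho)$ of a cap of $S_x$ of area $\gtrsim\rho^{m-1}$. These caps have bounded overlap. If $y$ is in the cap and $x+z$ is in the corresponding slab, then $|z|\lesssim\rho$ and $|z\cdot(y-x)|\lesssim\delta$. Let $V_x$ be the direction space of $F_x$, and let $\sigma$ be the normalized measure on its unit sphere. Writing $y=c_x+r_x\omega$, we obtain
\begin{equation}\label{eq:W2}
W(x)\lesssim\Big(\frac{r_x}\rho\Big)^{m-1}\int_{|z|\lesssim\rho}\sigma\big\{\omega\colon|r_x\,z\cdot\omega+z\cdot(c_x-x)|\lesssim\delta\big\}\,d\mu(x+z).
\end{equation}

For $m\ge2$, $u\in V_x$ and $q\in\R$, one has the elementary bound
\[
\sigma\{\omega\colon|u\cdot\omega+q|\le\eps\}\lesssim\Big(\frac{\eps}{|u|+|q|}\Big)^{1/2}.
\]
Let $z^*$ be the projection of $z$ onto the $(m+1)$-dimensional space spanned by $V_x$ and $x-c_x$. Since $x-c_x$ is orthogonal to $V_x$ and has length $a_x$, the integrand in \eqref{eq:W2} is
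\[
\lesssim\min\Big\{1,\Big(\frac{\delta}{b_x|z^*|}\Big)^{1/2}\Big\}.
\]
The orthogonal complement of that space has dimension $m-1$. So the ball condition gives
\[
\mu\{x+z\colon|z|\lesssim\rho,\ |z^*|\le\lambda\}\lesssim\rho^{m-1}\lambda^\eta\qquad(\lambda\gtrsim\delta).
\]
Summing over dyadic $\lambda\ge\delta/b_x$, and using $\eta<1/2$, we find that the integral in \eqref{eq:W2} is $\lesssim\rho^{m-1}(\delta/b_x)^\eta$. This proves \eqref{eq:W}.

By \eqref{eq:radii} and \eqref{eq:W}, the first sum in \eqref{eq:CS} is $\lesssim r^{m-1-\eta}\delta^\eta$, and the second is $\lesssim r^{-\eta}\delta^\eta$. Hence
\[
|H_r|\lesssim r^{(m-1-2\eta)/2}\,\delta^\eta .
\]
The exponent of $r$ is positive because $m\ge2$. Summing over $r$ gives $|\mathcal G_2|\lesssim\delta^\eta$, and Proposition \ref{prop:structure} then gives $|\mathcal G|\lesssim\delta^\eta$. \qed

\end{document}
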